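\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\e}{\varepsilon}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\supp}{\operatorname{supp}}

\title{An Elekes--R\'onyai theorem for Falconer's problem in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the real analytic functions $\Phi$ on $\R^2\times\R^2$, with rotational curvature not identically zero, for which the threshold $3/2$ of Falconer and of Eswarathasan, Iosevich, and Taylor is sharp. If $\Phi$ is locally of the form
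\[
g\big(h(x)+k(y)+a(x)b(y)\big),
\]
then there are sets $A,B$ of dimension $3/2$ such that $\Phi(A\times B)$ has measure zero. Otherwise, $\Phi(A\times B)$ has positive Lebesgue measure whenever $\dim_HA,\dim_HB>3/2-c$, where $c>0$ is an absolute constant. The same dichotomy holds for unequal dimensions with sum $3$.

The second alternative includes the dot product. Outside a larger explicit family of functions, the threshold is at most $19/13$. We also obtain the threshold $d/2+1/3$ in $\R^d$ under a Poisson bracket condition.

\medskip
\noindent\textbf{Keywords.} Falconer problem, Elekes--R\'onyai theorem, Fourier integral operators, uncertainty principle.

\noindent\textbf{MSC.} 28A75, 28A80, 42B20, 35S30.
\end{abstract}

\maketitle

\section{Introduction}

In this article we ask when the basic dimensional threshold in Falconer-type problems can be lowered. In the plane we give a complete answer for analytic functions with rotational curvature: up to changes of variables, exactly one function attains the threshold.

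\subsection{Falconer-type problems and special forms}
Let $\Omega\subset\R^d\times\R^d$ be connected and open, and let $\Phi:\Omega\to\R$ be smooth. For $A\times B\subset\Omega$, the \emph{configuration set} of $A$ and $B$ is
\[
\Delta_\Phi(A,B):=\{\Phi(x,y):x\in A,\ y\in B\}.
\]
Falconer \cite{Fal85} proved that for $\Phi(x,y)=|x-y|$ the set $\Delta_\Phi(A,A)$ has positive measure if $\dim_HA>\frac{d+1}{2}$. Eswarathasan, Iosevich, and Taylor showed that this exponent depends only on the \emph{rotational curvature} of Phong and Stein \cite{PS86},
\[
J_\Phi:=\det\begin{bmatrix}0&\nabla_y\Phi\\ (\nabla_x\Phi)^T&\nabla^2_{xy}\Phi\end{bmatrix}.
\]
Their theorem is stated for metrics; the following form is in \cite{Pha26}.

\begin{theorem}[Eswarathasan, Iosevich, and Taylor \cite{EIT11}]\label{thm:EIT}
Suppose that $J_\Phi$ vanishes nowhere. If $A,B$ are compact and $\dim_HA+\dim_HB>d+1$, then $\calL^1(\Delta_\Phi(A,B))>0$.
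\end{theorem}

Much more is known for distance functions. In the Euclidean plane, $3/2$ was first lowered by Bourgain \cite{Bou94}, then to $4/3$ by Wolff \cite{Wol99} and to $5/4$ by Guth, Iosevich, Ou, and Wang \cite{GIOW20}. Iosevich, Liu, and Xi \cite{ILX22} obtained $5/4$ on Riemannian surfaces. Falconer's conjectured threshold $d/2$ was recently reached by OpenAI \cite{OAI26} for the Euclidean norm, and by Wang \cite{Wan26} for all positively curved norms.

These improvements use a second curvature, the cinematic curvature, which does not follow from $J_\Phi\ne0$. It vanishes for the dot product, where the threshold recorded in \cite{IS20,Tse25} is still that of Theorem \ref{thm:EIT}. For some functions no improvement is possible. The basic example is
\begin{equation}\label{eq:model}
\Phi_0(x,y)=x_2+y_2+x_1y_1,
\end{equation}
which maps the grid $q^{-1}\Z\times q^{-2}\Z$, taken in both variables, into $q^{-2}\Z$. This is Valtr's parabolic grid; see \cite{IS10}, and \cite{ASTV26} for finite fields. It leaves open the following question.

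\medskip
\emph{For which functions $\Phi$ is Theorem \ref{thm:EIT} sharp?}
\medskip

When $d=1$, this is a question of Elekes--R\'onyai type \cite{ER00}. Raz and Zahl \cite{RZ24} proved that an analytic function of two real variables expands Hausdorff dimension unless it is locally of the form $g(h(x)+k(y))$. Away from this form, Pham \cite{Pha26} obtained positive measure when both dimensions exceed $5/6$, and Li, Pham, Pham, and Shen \cite{LPPS26} lowered this to $3/4$. We answer the question when $d=2$.

\begin{definition}\label{def:special}
Let $d=2$ and let $\Phi$ be real analytic. We say that $\Phi$ is of \emph{special form} if on some nonempty open subset of $\Omega$,
\[
\Phi(x,y)=g\big(h(x)+k(y)+a(x)b(y)\big)
\]
for real-valued analytic functions $g,h,k,a,b$.
\end{definition}

Our main result is the following.

\begin{theorem}\label{thm:main}
For every $\alpha\in(1,2)$ there is $c=c(\alpha)>0$ with the following property. Let $\Omega\subset\R^2\times\R^2$ be connected and open, and let $\Phi:\Omega\to\R$ be real analytic with $J_\Phi\not\equiv0$.
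\begin{itemize}
\item[(i)] If $\Phi$ is of special form, there are compact sets $A,B$ with $A\times B\subset\Omega$ such that
\[
\dim_HA\ge\alpha,\qquad\dim_HB\ge3-\alpha,\qquad\calL^1(\Delta_\Phi(A,B))=0.
\]
\item[(ii)] If $\Phi$ is not of special form, then $\calL^1(\Delta_\Phi(A,B))>0$ for all Borel sets $A,B$ with $A\times B\subset\Omega$ and
\[
\dim_HA>\alpha-c,\qquad\dim_HB>3-\alpha-c.
\]
\end{itemize}
\end{theorem}

\begin{remark}\label{rem:main}
(i) The constant $c$ does not depend on $\Phi$. Taking $\alpha=3/2$, the threshold for two sets of equal dimension is either exactly $3/2$ or at most $3/2-c(3/2)$.

(ii) In part (ii) we prove more: the image under $\Phi$ of any product of Frostman measures with exponents $\alpha-c$ and $3-\alpha-c$ is absolutely continuous.

(iii) Among the functions $x_2-y_2+(x_1-y_1)^\ell$ on $\{x_1>y_1\}$, with $\ell\in\R\setminus\{0,1\}$, only $\ell=2$ is of special form.

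(iv) For norms and Riemannian metrics, the results quoted above give better exponents. The content of Theorem \ref{thm:main} is that it covers every analytic function with $J_\Phi\not\equiv0$.
\end{remark}

One consequence is a continuous counterpart of the theorem of Hanson, Roche-Newton, and Senger \cite{HRS23}, who passed the Szemer\'edi--Trotter exponent for dot products of finite planar sets.

\begin{corollary}\label{cor:dot}
There is $c>0$ such that $\{x\cdot y:x\in A,\ y\in B\}$ has positive Lebesgue measure for all Borel sets $A,B\subset\R^2$ of dimension greater than $3/2-c$.
\end{corollary}

\subsection{Explicit thresholds}
We call $\Phi$ \emph{cylindrical} if on some nonempty open subset of $\Omega$,
\begin{equation}\label{eq:cyl}
\Phi(x,y)=g\big(h(x)+k(y)+\psi(a(x),b(y))\big)
\end{equation}
for real-valued analytic functions $g,h,k,a,b,\psi$. The constant in Theorem \ref{thm:main} is not explicit, but this is due to the cylindrical functions alone.

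\begin{theorem}\label{thm:explicit}
Let $\Phi$ be as in Theorem \ref{thm:main}, and suppose that $\Phi$ is not cylindrical. Then $\calL^1(\Delta_\Phi(A,B))>0$ for all Borel sets with $A\times B\subset\Omega$ and $\dim_HA,\dim_HB>19/13$.
\end{theorem}

In any dimension, near a point where $J_\Phi\neq0$, there is a unique function $p(t,x,\xi)$, homogeneous of degree one in $\xi$, such that
\[
p\big(\Phi(x,y),x,\nabla_x\Phi(x,y)\big)=1.
\]
Write $\{f,g\}=\nabla_\xi f\cdot\nabla_xg-\nabla_xf\cdot\nabla_\xi g$ for the Poisson bracket.

\begin{theorem}\label{thm:higher}
Let $\Phi$ be smooth near $(x_0,y_0)\in\R^d\times\R^d$. Suppose that $J_\Phi(x_0,y_0)\ne0$ and that $\{p,\partial_tp\}\neq0$ at $(\Phi(x_0,y_0),x_0,\nabla_x\Phi(x_0,y_0))$. Then there are neighborhoods $U$ of $x_0$ and $V$ of $y_0$ such that $\calL^1(\Delta_\Phi(A,B))>0$ for all Borel sets $A\subset U$, $B\subset V$ with
\[
\dim_HA+\dim_HB>d+\tfrac23 .
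\]
\end{theorem}

We now outline the proof of Theorem \ref{thm:main}. Let $\nu$ be the image under $\Phi$ of a product $\mu\times\mu'$ of Frostman measures. The quantity $\|\nu\|_2^2$ is an integral over the collisions $\Phi(x,y)=\Phi(x',y')$. Pham \cite{Pha26}, extending the partition method of Greenleaf, Iosevich, and Taylor \cite{GIT22,GIT24}, estimates such integrals by pairing the variables $(x,y')$ with $(x',y)$. The gain there comes from the norm of the resulting operator. For many of our functions, such as the dot product, the operator norm gives no gain. We prove instead a phase space form of the pairing, which records where the Fourier energies of $\mu$ and $\mu'$ must lie: on the set where $p$ agrees with its counterpart $q$ in the $y$ variable.

A planar Frostman measure of dimension between $1$ and $2$ cannot keep its energy near a curved arc in frequency, near a single frequency, or over a curve in space. This gives a gain unless $p$ and $q$ are both vector fields, up to factors depending only on $t$. In that case $\Phi$ is cylindrical, and the problem becomes a one-dimensional uncertainty principle with phase $\psi$. The nonlinear uncertainty principle of Cohen and Dyatlov \cite{CD26} applies unless the measures are evenly spread at the square root scale, a case that we treat by a large sieve argument. Both arguments need $\partial_u\partial_v\log|\psi_{uv}|\neq0$, and this expression vanishes identically only for special forms.

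Section \ref{sec:background} collects the background. Section \ref{sec:phase} proves the phase space estimate. Sections \ref{sec:curved} and \ref{sec:cyl} treat the curved and cylindrical cases, and Section \ref{sec:proofs} completes the planar proofs. Theorem \ref{thm:higher} is proved in Section \ref{sec:higher}, and Section \ref{sec:final} lists some open questions.

\subsection*{Notation}
We use $\widehat\mu(\xi)=\int e^{-ix\cdot\xi}\,d\mu(x)$. The mass of $\mu$ is $\|\mu\|$, the Lebesgue measure of a set $E$ is $|E|$, and $H^a$ is the $L^2$ Sobolev space of order $a$. Constants in $\lesssim$, $\approx$ and $O(\cdot)$ may depend on $\Phi$, on fixed neighborhoods and exponents, and on Frostman constants. They never depend on the large parameter $\lambda$. A quantity is $O(\lambda^{-\infty})$ if it is $O(\lambda^{-N})$ for every $N$. For a function $\psi(u,v)$ with $\psi_{uv}\ne0$, put
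\[
\kappa_\psi:=\partial_u\partial_v\log|\psi_{uv}|.
\]

\section{Background on oscillatory integrals and Frostman measures}\label{sec:background}

\subsection{Operator estimates}
We use three classical estimates.

\begin{theorem}\label{thm:classical}
Let $\chi$ be smooth and compactly supported.
\begin{itemize}
\item[(i)] \emph{(\cite{Hor71,PS86})} If $d=2$ and $J_\Phi\ne0$ on $\supp\chi$, then the operators
\[
R_tg(x)=\int\delta_0(\Phi(x,y)-t)\,\chi(x,y)g(y)\,dy
\]
are bounded from $L^2$ to $H^{1/2}$, uniformly in $t$.
\item[(ii)] \emph{(\cite{Hor73})} If $\psi_{uv}\neq0$ on $\supp\chi\subset\R^2$, then for $\theta\ge1$,
\[
\Big|\iint e^{-i\theta\psi(u,v)}\chi(u,v)F(u)G(v)\,du\,dv\Big|\lesssim\theta^{-1/2}\|F\|_2\|G\|_2 .
\]
\item[(iii)] \emph{(\cite{MT85})} A Fourier integral operator of order $m$ with compactly supported kernel, whose canonical relation has at most Whitney fold singularities in both projections, maps $H^a$ to $H^{a-m-1/6}$.
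\end{itemize}
\end{theorem}

The next theorem rests on Shmerkin's nonlinear projection theorem \cite{Shm23}. For $Y\subset\R$, let $Y(r)=Y+[-r,r]$, and let $\mathbf M_r(Y)$ be the supremum of $|Y\cap I|$ over intervals $I$ of length $r$.

\begin{theorem}[{Cohen and Dyatlov \cite[Theorem 1.1]{CD26}}]\label{thm:CD}
For each $\zeta\in(0,0.1]$ there is $\beta\in(0,\zeta/2]$ such that the following holds for $0<\e\le0.1\beta$ and $0<\delta\le1$. Let $\Theta$ be real and smooth on an open set $\mathcal U\subset\R^2$, with $\Theta_{uv}\ne0$ and $\kappa_\Theta\ne0$. Let $\chi\in C_c^\infty(\mathcal U)$, and put
\[
\mathcal Bf(u)=(2\pi\delta)^{-1/2}\int e^{i\Theta(u,v)/\delta}\chi(u,v)f(v)\,dv.
\]
Suppose that Borel sets $X,Y\subset\R$ and numbers $C_0,\fm>0$ satisfy
\begin{gather}
\mathbf M_{|Y(\delta^{1/2})|}(Y)\le C_0\delta^\zeta\fm,\qquad
\mathbf M_{\delta^\beta}(Y)\le C_0\delta^{33\e}\fm,\label{eq:CD1}\\
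\mathbf M_r(Y)\le C_0r^{1-\zeta}\delta^{\zeta-\beta}\quad\text{for }\delta\le r\le\delta^{1/2},\label{eq:CD2}\\
|X|\,\fm\le C_0\delta^{1-\e},\qquad|Y|\le\fm.\label{eq:CD3}
\end{gather}
Then $\|1_X\mathcal B1_Y\|_{L^2\to L^2}\le C\delta^\e$. For given $\zeta,\e$, the constant $C$ depends only on $C_0$, $\mathcal U$, a compact set containing $\supp\chi$, finitely many seminorms of $\Theta$ and $\chi$, and lower bounds for $|\Theta_{uv}|$ and $|\kappa_\Theta|$.
\end{theorem}

\subsection{Frostman measures}
A finite measure $\mu$ is \emph{$s$-Frostman} if $\mu(B(x,r))\le Cr^s$ for all $x$ and all $r>0$. A Borel set of dimension greater than $s$ contains the support of a compactly supported $s$-Frostman probability measure \cite{Mat15}. In the next three lemmas all measures are on $\R^2$.

\begin{lemma}\label{lem:null}
Let $\mu,\mu'$ be Frostman measures with exponents greater than $1$. If $F\not\equiv0$ is analytic on a connected open subset of $\R^2\times\R^2$, then $(\mu\times\mu')\{F=0\}=0$.
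\end{lemma}

\begin{proof}
Each zero of a nonzero analytic function on a disc is a regular zero of one of its derivatives. So the zero set lies in countably many smooth curves, and is null for $\mu$ and $\mu'$. Now work on a product of two discs, and choose $y_0$ with $F(\cdot,y_0)\not\equiv0$. For $\mu$-almost every $x$ we have $F(x,y_0)\neq0$, hence $F(x,\cdot)\not\equiv0$. Fubini's theorem finishes the proof.
\end{proof}

\begin{lemma}\label{lem:ball}
If $\mu$ is $s$-Frostman, then $\int_{B(\xi_0,R)}|\widehat\mu|^2\lesssim R^{2-s}\|\mu\|$ for all $\xi_0$ and $R>0$.
\end{lemma}

\begin{proof}
Choose a Schwartz function $f\ge1_{B(0,1)}$ with $\widehat f$ compactly supported. The integral is at most
\[
\int f\Big(\frac{\xi-\xi_0}{R}\Big)|\widehat\mu(\xi)|^2\,d\xi\le R^2\iint|\widehat f(R(x-x'))|\,d\mu(x)\,d\mu(x')\lesssim R^{2-s}\|\mu\|.\qedhere
\]
\end{proof}

The following is a weak form of Wolff's estimate for circular means \cite{Wol99}. We need it uniformly over a family of curves, so we give a proof by the high-low method of \cite{GSW19}.

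\begin{lemma}\label{lem:curve}
Let $\mu$ be $s$-Frostman, $1<s<2$. Let $\varphi\in C^2(\R)$ satisfy $|\varphi(0)|+|\varphi'(0)|\le C_0$ and $C_0^{-1}\le|\varphi''|\le C_0$. For $0<r<1$, put $E=\{\xi:|\xi_1|\le C_0,\ |\xi_2-\varphi(\xi_1)|\le r\}$. Then
\[
\int_{\lambda E}|\widehat\mu|^2\lesssim r^{\frac{(2-s)^2}{3-s}}\lambda^{2-s}\|\mu\|.
\]
\end{lemma}

\begin{proof}
Replace $\mu$ by $\lambda^s$ times its image under $x\mapsto\lambda x$. This preserves the Frostman constant and reduces the claim to $\lambda=1$. It suffices to prove
\begin{equation}\label{eq:weighted}
\int|f|^2\,d\mu\lesssim r^{\frac{(2-s)^2}{3-s}}\|f\|_2^2\qquad\text{when }\supp\widehat f\subset E.
\end{equation}
Indeed, the lemma follows on taking $\widehat f=1_E\widehat\mu$ and applying Cauchy--Schwarz to $\int\bar f\,d\mu$.

Tile the plane by squares $S$ of side $1/r$. Multiplying $f$ by translates of a band-limited Schwartz function at scale $1/r$, we obtain functions $f_S$ with $|f_S|\ge|f|$ on $S$ and $\sum_S\|f_S\|_2^2\lesssim\|f\|_2^2$. Their Fourier supports lie in the $r$-neighborhood $E'$ of $E$. We have
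\begin{equation}\label{eq:overlap}
|E'\cap(E'+\omega)|\lesssim r^2/|\omega|.
\end{equation}
For $|\omega|\lesssim r$ this holds because $|E'|\lesssim r$. For larger $\omega$, a nonempty intersection forces $|\omega_1|\gtrsim|\omega|$. The condition $\varphi(\xi_1)-\varphi(\xi_1-\omega_1)=\omega_2+O(r)$ then confines $\xi_1$ to an interval of length $O(r/|\omega|)$.

Let $\mu_S=\mu|_S$, so $\|\mu_S\|\lesssim r^{-s}$. Split $\int|f_S|^2d\mu_S$ smoothly according to the frequency $\omega$ of $|f_S|^2$. Smoothing $\mu_S$ at scale $1/\theta$ gives a function bounded by $O(\theta^{2-s})$. Hence the frequencies $|\omega|\lesssim\theta$ contribute $O(\theta^{2-s}\|f_S\|_2^2)$.

For dyadic $\theta'\ge\theta$, Cauchy--Schwarz and \eqref{eq:overlap} give
\[
\int_{|\omega|\approx\theta'}\big|\widehat{|f_S|^2}\big|^2\lesssim\frac{r^2}{\theta'}\|f_S\|_2^4,
\]
while Lemma \ref{lem:ball} gives $\int_{|\omega|\approx\theta'}|\widehat{\mu_S}|^2\lesssim(\theta')^{2-s}r^{-s}$. Summing over $\theta'$ and using $s>1$,
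\[
\int|f_S|^2\,d\mu_S\lesssim\big(\theta^{2-s}+r^{1-s/2}\theta^{(1-s)/2}\big)\|f_S\|_2^2 .
\]
Take $\theta=r^{(2-s)/(3-s)}$ and sum over $S$ to obtain \eqref{eq:weighted}.
\end{proof}

From now on $\mu$ and $\mu'$ are compactly supported, have mass at most one, and are $s$- and $s'$-Frostman, respectively. The \emph{configuration measure} is $\nu=\Phi_*(\mu\times\mu')$. If $\int_\lambda^{2\lambda}|\widehat\nu|^2\lesssim\lambda^{-\e}$ for some $\e>0$ and all large $\lambda$, then $\nu\in L^2$.

\section{The configuration measure in phase space}\label{sec:phase}

\subsection{Two Hamiltonians}
Suppose that $J_\Phi(x_0,y_0)\ne0$. In particular, neither $\nabla_x\Phi$ nor $\nabla_y\Phi$ vanishes there. The maps
\begin{equation}\label{eq:LR}
L(x,y,\theta)=(\Phi,x,\theta\nabla_x\Phi),\qquad L'(x,y,\theta)=(\Phi,y,\theta\nabla_y\Phi)
\end{equation}
have Jacobians $\pm\theta^{d-1}J_\Phi$, and they commute with dilations in the last variable. So for a small neighborhood $W$ of $(x_0,y_0)$, each maps $W\times(0,\infty)$ diffeomorphically onto a conic open set. Let $p$ and $q$ be the $\theta$-components of the inverses:
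\begin{equation}\label{eq:pq}
p(\Phi,x,\theta\nabla_x\Phi)=\theta=q(\Phi,y,\theta\nabla_y\Phi).
\end{equation}
These functions are positive and homogeneous of degree one in the last variable. They are analytic if $\Phi$ is.

\subsection{The collision estimate}\label{sec:setup}
Let $d=2$. Choose a compact interval $T$ centered at $\Phi(x_0,y_0)$, open discs $U\ni x_0$ and $V\ni y_0$, and compact truncated sectors $K,K'\subset\R^2\setminus\{0\}$. We require that $p$ be defined near $T\times\overline U\times K$ and $q$ near $T\times\overline V\times K'$. After shrinking $U$ and $V$, we may also require that $\overline U\times\overline V\subset W$, and that on this set
\[
\Phi\in\operatorname{Int}T,\qquad\theta\nabla_x\Phi\in\operatorname{Int}K,\qquad\theta\nabla_y\Phi\in\operatorname{Int}K'\qquad(\tfrac14\le\theta\le4).
\]
The interval, the discs and the apertures of the sectors can be taken as small as we wish. Assume that $\supp\mu\subset U$ and $\supp\mu'\subset V$.

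Fix $\eta\in(0,1/2)$ and put $\rho=\lambda^{-\eta}$. Take $\phi\in C_c^\infty((-1,1))$, $\phi\ge0$, whose integer translates sum to one. For $n\in\Z^2$, let
\[
x_n=\rho n,\qquad d\mu_n(x)=\phi(x_1/\rho-n_1)\phi(x_2/\rho-n_2)\,d\mu(x).
\]
Only indices with $\mu_n\neq0$ will be used. Define a measure $\calE$ on $U\times K$ by
\[
\calE(\Sigma)=\sum_n\int_{\lambda K}1_\Sigma(x_n,\xi/\lambda)\,|\widehat{\mu_n}(\xi)|^2\,d\xi,
\]
and define $\calE'$ on $V\times K'$ from $\mu'$ in the same way. By Lemma \ref{lem:ball},
\begin{equation}\label{eq:mass}
\|\calE\|\lesssim\lambda^{2-s},\qquad\|\calE'\|\lesssim\lambda^{2-s'}.
\end{equation}

\begin{proposition}\label{prop:collision}
There is a constant $C$ such that for large $\lambda$,
\[
\int_\lambda^{2\lambda}|\widehat\nu|^2\lesssim\frac1\lambda\int_T(\calE\times\calE')\big\{(z,w):|p(t,z)-q(t,w)|\le C\rho\big\}\,dt+O(\lambda^{-\infty}).
\]
\end{proposition}

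Discarding the constraint gives the bound $\lambda^{3-s-s'}$, which is Theorem \ref{thm:EIT} in the plane.

\begin{proof}
\emph{Step 1: localization in $t$.} Let $t_j=j\rho$, $\phi_j(t)=\phi(t/\rho-j)$ and $\nu_j=\phi_j\nu$. Take a smooth $\chi_0\ge1_{[1,2]}$ supported in $[1/2,3]$. If $|j-j'|\ge3$, the supports of $\nu_j$ and $\nu_{j'}$ are $\rho$-separated. Since $\lambda\rho\ge\lambda^{1/2}$, it follows that
\[
\int\chi_0(\theta/\lambda)\,\widehat{\nu_j}(\theta)\,\overline{\widehat{\nu_{j'}}(\theta)}\,d\theta=O(\lambda^{-\infty}).
\]
Therefore
\begin{equation}\label{eq:step1}
\int_\lambda^{2\lambda}|\widehat\nu|^2\lesssim\sum_{j,l}\int_{\Theta_l}|\widehat{\nu_j}|^2+O(\lambda^{-\infty}),\qquad\Theta_l=\lambda\,[l\rho,(l+1)\rho].
\end{equation}
The sum runs over the $O(\rho^{-2})$ pairs for which $\nu_j\ne0$ and $\Theta_l$ meets $[\lambda/2,3\lambda]$.

\emph{Step 2: localization in phase space.} For a large constant $C_1$, put
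\[
\Sigma_{jl}=\{z\in U\times K:|p(t_j,z)-l\rho|\le C_1\rho\},\qquad\Sigma^n_{jl}=\{\xi:(x_n,\xi/\lambda)\in\Sigma_{jl}\}.
\]
Take $\tilde\phi\in C_c^\infty(B(0,2))$ equal to one on $[-1,1]^2$, let $\tilde\phi_n(x)=\tilde\phi(x/\rho-n)$, and set
\[
f_{jl}=\sum_n\tilde\phi_n\cdot\big(1_{\Sigma^n_{jl}}\widehat{\mu_n}\big)^{\vee}.
\]
Define $\Sigma'_{jl}$ and $g_{jl}$ likewise from $q$ and $\mu'$. Bounded overlap and Plancherel's theorem give
\[
\|f_{jl}\|_2^2\lesssim\calE(\Sigma_{jl}),\qquad\|g_{jl}\|_2^2\lesssim\calE'(\Sigma'_{jl}).
\]
As $0\notin K$, we have $\widehat{f_{jl}}=O(\lambda^{-\infty})$ on a ball of radius comparable to $\lambda$ about the origin. Hence
\begin{equation}\label{eq:negnorm}
\|f_{jl}\|^2_{H^{-1/2}}\lesssim\lambda^{-1}\calE(\Sigma_{jl})+O(\lambda^{-\infty}).
\end{equation}

We claim that, uniformly for $\theta\in\Theta_l$ and $y\in V$,
\begin{equation}\label{eq:replace}
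\int e^{-i\theta\Phi(x,y)}\phi_j(\Phi(x,y))\,\big(d\mu(x)-f_{jl}(x)\,dx\big)=O(\lambda^{-\infty}).
\end{equation}
Since $\mu_n=\tilde\phi_n\mu_n$, Fourier inversion writes the left side as
\[
\frac1{(2\pi)^2}\sum_n\int_{\xi\notin\Sigma_{jl}^n}\widehat{\mu_n}(\xi)\Big(\int e^{i(x\cdot\xi-\theta\Phi(x,y))}\phi_j(\Phi(x,y))\tilde\phi_n(x)\,dx\Big)d\xi .
\]
The inner integral vanishes unless $\Phi(x_n,y)=t_j+O(\rho)$. In that case put $\xi^*=\theta\nabla_x\Phi(x_n,y)$. By \eqref{eq:pq},
\[
p(t_j,x_n,\xi^*/\lambda)=\theta/\lambda+O(\rho)=l\rho+O(\rho).
\]
Choose $C_2\geq1$ so that $|\theta\nabla_x\Phi(x,y)-\xi^*|\le\frac12C_2\rho\lambda$ on $\supp\tilde\phi_n$. If $C_1$ is large enough, then $\Sigma_{jl}^n$ contains $B(\xi^*,C_2\rho\lambda)$.

For $\xi$ outside this ball, substitute $x=x_n+\rho x'$. The amplitude then has bounded derivatives. The gradient of the phase has size at least $\frac12\rho|\xi-\xi^*|\gtrsim\lambda\rho^2$, and its higher derivatives are $O(\lambda\rho^2)$. Integration by parts bounds the inner integral by $O((\rho|\xi-\xi^*|)^{-N})$ for every $N$. Since $\lambda\rho^2=\lambda^{1-2\eta}$ and $\sum_n\|\widehat{\mu_n}\|_\infty\le1$, this proves \eqref{eq:replace}.

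\emph{Step 3: summation.} Apply \eqref{eq:replace} and then its analogue in $y$, noting that $\|f_{jl}\|_1$ is at most a power of $\lambda$. Define $R_t$ with an amplitude supported in $U\times V$ and equal to one near $\supp\mu\times\supp\mu'$. For $\theta\in\Theta_l$,
\[
\widehat{\nu_j}(\theta)=\int e^{-i\theta t}\phi_j(t)\Big(\int f_{jl}\,R_tg_{jl}\,dx\Big)dt+O(\lambda^{-\infty}).
\]
Plancherel's theorem in $t$, Theorem \ref{thm:classical}(i) and \eqref{eq:negnorm} yield
\[
\int_{\Theta_l}|\widehat{\nu_j}|^2\lesssim\rho\lambda^{-1}\calE(\Sigma_{jl})\,\calE'(\Sigma'_{jl})+O(\lambda^{-\infty}).
\]
For fixed $j$, the sets $\Sigma_{jl}\times\Sigma'_{jl}$ have bounded overlap. They lie in $\{|p(t,z)-q(t,w)|\le C\rho\}$ for every $t\in[t_j,t_j+\rho]$. Summing over $l$ and $j$ in \eqref{eq:step1} completes the proof.
\end{proof}

\section{Improved thresholds: the curved case}\label{sec:curved}

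Put $m(t,x,\xi)=\partial_t\log p(t,x,\xi)$. This function is homogeneous of degree zero in $\xi$.

\begin{definition}
A point $(x_0,y_0)$ with $J_\Phi\neq0$ is \emph{curved} if one of the following holds at $L(x_0,y_0,1)$, or if the analogous condition holds for $q$ at $L'(x_0,y_0,1)$:
\begin{itemize}
\item[(C1)] $\nabla_\xi^2p\ne0$;
\item[(C2)] $\nabla_\xi m\ne0$;
\item[(C3)] $m$ is independent of $\xi$ near the point, and $\nabla_xm\ne0$.
\end{itemize}
\end{definition}

Condition (C1) is the cinematic curvature condition. The other two concern the way $p$ changes with $t$. For $1<s<2$, let
\[
\gamma(s)=\min\Big\{\frac{s-1}{3},\ \frac{(2-s)^2}{3-s}\Big\}.
\]
Then $0<\gamma(s)\le(2-s)/3$, and $\gamma(s)=(s-1)/3$ for $s\le3/2$.

\begin{proposition}\label{prop:curved}
Every curved point has a neighborhood $U\times V$ with the following property. If $\supp\mu\subset U$, $\supp\mu'\subset V$, $s,s'\in(1,2)$, and
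\[
s+s'>3-\tfrac12\min\{\gamma(s),\gamma(s')\},
\]
then $\nu\in L^2$.
\end{proposition}

\begin{proof}
By symmetry, assume that the condition holds for $p$. Choose the sets in Section \ref{sec:setup} so small that it holds uniformly on $T\times\overline U\times K$. Let $M$ be the integral over $T$ in Proposition \ref{prop:collision}. We will show that
\begin{equation}\label{eq:M}
M\lesssim\rho^{\gamma(s)}\lambda^{4-s-s'}.
\end{equation}
This gives $\int_\lambda^{2\lambda}|\widehat\nu|^2\lesssim\lambda^{3-s-s'-\eta\gamma(s)}$, and the proposition follows on taking $\eta$ close to $1/2$.

\emph{Case (C1).} By homogeneity, $(\nabla^2_\xi p)\xi=0$, and $\xi$ is transverse to the level curves of $p(t,x,\cdot)$. So the nonzero matrix $\nabla_\xi^2p$ defines a quadratic form that is nonzero on their tangents. In the narrow sector, these level curves are therefore graphs, in suitable orthogonal coordinates, with curvature bounded above and below.

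Fix $t$, $w$ and $n$. The set of $\xi\in K$ with $|p(t,x_n,\xi)-q(t,w)|\le C\rho$ lies within $O(\rho)$ of one such graph. Apply Lemma \ref{lem:curve} to $\mu_n$ and sum over $n$. This bounds the $\calE$-measure of the admissible $z$ by $O(\rho^{\gamma(s)}\lambda^{2-s})$. Integrating in $w$ and $t$ and using \eqref{eq:mass} gives \eqref{eq:M}.

\emph{Cases (C2) and (C3).} Put $r=\rho^{1/3}$ and
\[
H(t)=H_{z,w}(t)=\log p(t,z)-\log q(t,w).
\]
The constraint in $M$ implies $|H(t)|\lesssim\rho$, and $H''$ is uniformly bounded.

First consider the part of $M$ where $|H'(t)|\ge r$. Fix $z,w$, and divide $T$ into $O(1/r)$ intervals on which $H'$ varies by at most $r/2$. If $|H'|\geq r$ somewhere on one of them, then $|H|\lesssim\rho$ on a subset of it of measure $O(\rho/r)$. By \eqref{eq:mass}, this part of $M$ is $O(\rho r^{-2}\lambda^{4-s-s'})$, and $\rho r^{-2}=\rho^{1/3}\le\rho^{\gamma(s)}$.

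For the remaining part, fix $t$ and $w$. Then $z=(x_n,\xi)$ satisfies
\begin{equation}\label{eq:two}
|p(t,x_n,\xi)-b_1|\le C\rho,\qquad|m(t,x_n,\xi)-b_2|\le r,
\end{equation}
where $b_1,b_2$ depend only on $t$ and $w$.

Under (C2), $m(t,x_n,\cdot)$ is a function of $\arg\xi$ with derivative bounded away from zero. The second condition in \eqref{eq:two} determines $\arg\xi$ up to $O(r)$, and the first then determines $|\xi|$ up to $O(r)$. By Lemma \ref{lem:ball}, these $z$ have $\calE$-measure $O((r\lambda)^{2-s})$.

Under (C3), the second condition confines $x_n$ to the $O(r)$-neighborhood of a curve, which is covered by $O(1/r)$ discs of radius $r$. Since $\rho\le r$, the corresponding $\mu_n$ have total mass $O(r^{s-1})$. By Lemma \ref{lem:ball}, these $z$ have $\calE$-measure $O(r^{s-1}\lambda^{2-s})$.

Both $r^{2-s}$ and $r^{s-1}$ are at most $\rho^{\gamma(s)}$. Integrating in $w$ and $t$ proves \eqref{eq:M}.
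\end{proof}

\section{Improved thresholds: the cylindrical case}\label{sec:cyl}

In this section $\psi$ is smooth near a compact rectangle $I\times I'$, on which
\[
\psi_{uv}\ne0,\qquad\kappa_\psi\ne0.
\]
Let $\delta=1/\lambda$ and $\theta\in[\lambda,2\lambda]$. For $F$ supported in $I$ and $G$ supported in $I'$, put
\[
\Lambda(F,G)=\iint e^{-i\theta\psi(u,v)}F(u)G(v)\,du\,dv.
\]

\subsection{A bilinear estimate}
The first condition in \eqref{eq:CD1} excludes sets that are evenly spread at scale $\delta^{1/2}$, such as progressions with that spacing. Sets of this kind can occur when both planar sets have dimension $3/2$, so we treat them first.

\begin{lemma}\label{lem:spread}
Let $\tau=1/100$. Suppose that $\|F\|_1,\|G\|_1\le1$ and that
\[
\int_J|F|+\int_J|G|\lesssim\delta^{-\tau}|J|\qquad\text{for all intervals $J$ with }|J|\ge\delta^{1/2}.
\]
Then $|\Lambda(F,G)|\lesssim\delta^{1/40}$.
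\end{lemma}

\begin{proof}
Divide $I'$ into intervals of length at most $r=\delta^{2/5}$, using $O(1/r)$ of them. Apply Cauchy--Schwarz in $u$ and then over these intervals. This gives
\[
|\Lambda(F,G)|^2\lesssim\int\Big|\int e^{-i\theta(\psi(u,v)-\psi(u,v'))}|F(u)|\,du\Big|\,d\Pi(v,v'),
\]
where $d\Pi=r^{-1}1_{\{|v-v'|\le r\}}|G(v)||G(v')|\,dv\,dv'$. Put $z=(v+v')/2$ and $\omega=\theta(v-v')$. The hypothesis on $G$ gives
\begin{equation}\label{eq:Pi}
\|\Pi\|\lesssim\delta^{-\tau},\qquad\Pi\{z\in J\}\lesssim\delta^{-2\tau}|J|\quad\text{if }|J|\ge r .
\end{equation}
It also shows that the pairs with $|v-v'|\le\delta^{1/2}$ have mass $O(\delta^{1/10-\tau})$. For the other pairs, $\delta^{-1/2}\le|\omega|\le2\delta^{-3/5}$, and Taylor expansion about $z$ gives
\[
\theta(\psi(u,v)-\psi(u,v'))=\omega\psi_v(u,z)+O(\delta^{1/5}).
\]
Consequently, for some function $\varsigma(v,v')$ of modulus one,
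\begin{equation}\label{eq:dual}
|\Lambda(F,G)|^2\lesssim\delta^{1/10-\tau}+\int_I|P|\,|F|\,du,
\end{equation}
where
\[
P(u)=\int_{|v-v'|>\delta^{1/2}}\varsigma\,e^{-i\omega\psi_v(u,z)}\,d\Pi .
\]

To estimate $P$ in $L^2$, consider the phase $\omega\psi_v(u,z)-\tilde\omega\psi_v(u,\tilde z)$. Use $\psi_v(u,\tilde z)$ as a new variable, which is allowed since $\psi_{uv}\neq0$. In this variable the phase has derivative $\omega Q(u)-\tilde\omega$, where
\[
Q(u)=\frac{\psi_{uv}(u,z)}{\psi_{uv}(u,\tilde z)},\qquad\partial_u\log Q=\int_{\tilde z}^z\kappa_\psi(u,v)\,dv .
\]
Its second derivative therefore has size comparable to $|\omega||z-\tilde z|$. Van der Corput's lemma \cite[Chapter VIII]{Ste93} gives
\[
\Big|\int_Ie^{-i(\omega\psi_v(u,z)-\tilde\omega\psi_v(u,\tilde z))}b(u)\,du\Big|\lesssim\|b\|_{C^1}\min\big\{1,\ \delta^{1/4}|z-\tilde z|^{-1/2}\big\}.
\]
Integrate this against $\Pi\times\Pi$, using \eqref{eq:Pi} and a dyadic decomposition in $|z-\tilde z|$. Take $b=1$ for $P$, and $b=\psi_{uv}(\cdot,z)\psi_{uv}(\cdot,\tilde z)$ for $P'$. We obtain
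\[
\|P\|_{L^2(I)}^2+\delta^{6/5}\|P'\|^2_{L^2(I)}\lesssim\delta^{-3\tau}(r+\delta^{1/4})\lesssim\delta^{1/4-3\tau}.
\]

Finally, divide $I$ into intervals $J$ of length comparable to $\delta^{3/5}$. On each of them,
\[
\int_J|F|\lesssim\delta^{1/2-\tau},\qquad\sup_J|P|^2\lesssim\delta^{-3/5}\int_J\big(|P|^2+\delta^{6/5}|P'|^2\big).
\]
The second bound is the Sobolev inequality used in Gallagher's proof of the large sieve. Summing over $J$ gives
\[
\int_I|P|^2|F|\lesssim\delta^{3/20-4\tau}\le\delta^{1/10}.
\]
By \eqref{eq:dual} and Cauchy--Schwarz, $|\Lambda(F,G)|^2\lesssim\delta^{1/20}$.
\end{proof}

\begin{proposition}\label{prop:bilinear}
For each $\sigma_0\in(0,1/2)$ there is $\e_0=\e_0(\sigma_0)>0$, independent of $\psi$, with the following property. Let $\sigma,\sigma'\in[\sigma_0,1-\sigma_0]$ and $\sigma+\sigma'\le1$. Suppose that
\[
\|F\|_1\le1,\qquad\|F\|_\infty\lesssim\delta^{\sigma-1},\qquad\int_J|F|\lesssim|J|^\sigma\quad\text{for all intervals }J,
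\]
and that $G$ satisfies the same bounds with $\sigma'$. Then
\[
|\Lambda(F,G)|\lesssim\delta^{(\sigma+\sigma'-1)/2+\e_0}.
\]
\end{proposition}

\begin{proof}
Let $\zeta=\sigma_0/100$, take $\beta$ from Theorem \ref{thm:CD}, and put $\e=\beta\sigma_0/33$ and $\e_0=\e/4$. Note that $\|F\|_2^2\lesssim\delta^{\sigma-1}$ and $\|G\|_2^2\lesssim\delta^{\sigma'-1}$. Define
\[
X=\{|F|\ge\delta^{\sigma-1+\e/2}\},\qquad Y=\{|G|\ge\delta^{\sigma'-1+\e/2}\}.
\]
Then $\|1_{X^c}F\|_2^2\le\delta^{\sigma-1+\e/2}$, and similarly for $G$. By Theorem \ref{thm:classical}(ii), the terms involving $1_{X^c}F$ or $1_{Y^c}G$ satisfy the required bound. We may thus assume that $F$ vanishes off $X$ and $G$ vanishes off $Y$.

Divide the line into intervals $J$ of length $\delta^{1/2}$. Let $Y_1$ be the part of $Y$ lying in those with $\int_J|G|\ge\delta^{1/2-\tau}$, where $\tau=1/100$. Define $X_1$ from $F$ in the same way.

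We check the hypotheses of Theorem \ref{thm:CD} for the pair $X,Y_1$, with $\fm=\delta^{1-\sigma'-\e/2}$. Chebyshev's inequality gives
\[
|X|\le\delta^{1-\sigma-\e/2},\qquad|Y_1|\le\fm,\qquad\mathbf M_r(Y_1)\lesssim\fm\,r^{\sigma'}\quad(r>0).
\]
The first two bounds imply \eqref{eq:CD3}, because $\sigma+\sigma'\le1$. At most $\delta^{\tau-1/2}$ intervals were selected, so $|Y_1(\delta^{1/2})|\le3\delta^\tau$. Since $\tau\sigma'\ge\zeta$ and $\beta\sigma'\ge33\e$, we obtain \eqref{eq:CD1}. For $r\ge\delta$,
\[
\fm\,r^{\sigma'}=r^{1-\zeta}\delta^{\zeta-\e/2}(\delta/r)^{1-\sigma'-\zeta}\le r^{1-\zeta}\delta^{\zeta-\beta},
\]
which gives \eqref{eq:CD2}.

Apply Theorem \ref{thm:CD} with $\Theta=-(\theta/\lambda)\psi$ and with $\chi=1$ on $I\times I'$. Uniformly in $\theta$,
\[
|\Lambda(F,1_{Y_1}G)|\lesssim\delta^{1/2+\e}\|F\|_2\|G\|_2\lesssim\delta^{(\sigma+\sigma'-1)/2+\e}.
\]
The same argument with the variables exchanged bounds $\Lambda(1_{X_1}F,1_{Y\setminus Y_1}G)$. The remaining term is $\Lambda(1_{X\setminus X_1}F,1_{Y\setminus Y_1}G)$. It is $O(\delta^{1/40})$ by Lemma \ref{lem:spread}, which suffices because $\e_0\le1/40$ and $\sigma+\sigma'\le1$.
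\end{proof}

\subsection{The configuration measure}

\begin{proposition}\label{prop:cyl}
Let $\Phi(x,y)=x_2+y_2+\psi(x_1,y_1)$. Suppose that $\supp\mu\subset\operatorname{Int}I\times\R$ and $\supp\mu'\subset\operatorname{Int}I'\times\R$. If $s,s'\in[1+\sigma_0,2-\sigma_0]$ and $3-\e_0(\sigma_0)<s+s'\le3$, then $\nu\in L^2$.
\end{proposition}

\begin{proof}
Let $\bar\mu$ be the projection of $\mu$ to the first coordinate. It is $(s-1)$-Frostman, since a bounded strip of width $r\leq1$ is covered by $O(1/r)$ discs of radius $r$.

We first replace the measures by functions. The function
\[
(u,v,u',v')\longmapsto\exp\big(-i\theta[\psi(u+\delta u',v+\delta v')-\psi(u,v)]\big)
\]
has derivatives of all orders bounded near $I\times I'\times[0,1]^2$, uniformly in $\lambda$ and $\theta$. Multiply it by a fixed cutoff and expand it in a Fourier series. The coefficients $c_n(\theta)$, $n\in\Z^4$, are $O((1+|n|)^{-5})$. Now insert
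\[
1=\delta^{-2}\iint1_{[u,u+\delta]}(x_1)\,1_{[v,v+\delta]}(y_1)\,du\,dv
\]
into $\widehat\nu(\theta)=\iint e^{-i\theta\Phi}\,d\mu\,d\mu'$, and use the series with $x_1=u+\delta u'$ and $y_1=v+\delta v'$. For large $\lambda$ we obtain
\begin{equation}\label{eq:series}
\widehat\nu(\theta)=\sum_nc_n(\theta)\,\Lambda(F_{n,\theta},G_{n,\theta}),
\end{equation}
where
\[
F_{n,\theta}(u)=\frac1\delta\int_{u\le x_1\le u+\delta}e^{-i\theta x_2}\varsigma_n(u,x_1)\,d\mu(x).
\]
Here $|\varsigma_n|=1$ and $\varsigma_n$ does not depend on $\theta$. The functions $G_{n,\theta}$ are defined similarly.

We have $|F_{n,\theta}(u)|\le\delta^{-1}\bar\mu([u,u+\delta])$, and likewise for $G_{n,\theta}$. Hence Proposition \ref{prop:bilinear} applies with $\sigma=s-1$ and $\sigma'=s'-1$, and
\begin{equation}\label{eq:sup}
\sup_{\lambda\le\theta\le2\lambda}|\widehat\nu(\theta)|\lesssim\lambda^{(3-s-s')/2-\e_0}.
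\end{equation}

Next, majorize $1_{[\lambda,2\lambda]}$ by a band-limited function, as in Lemma \ref{lem:ball}. This gives
\begin{align*}
\int_\lambda^{2\lambda}|F_{n,\theta}(u)|^2d\theta
&\lesssim\delta^{-3}(\mu\times\mu)\{x_1,x_1'\in[u,u+\delta],\ |x_2-x_2'|\lesssim\delta\}\\
&\lesssim\delta^{s-3}\bar\mu([u,u+\delta]).
\end{align*}
Thus $\int_\lambda^{2\lambda}\|F_{n,\theta}\|_2^2\,d\theta\lesssim\lambda^{2-s}$, and the same holds for $G_{n,\theta}$ with $s'$. By \eqref{eq:series}, Theorem \ref{thm:classical}(ii), and Cauchy--Schwarz in $\theta$,
\begin{equation}\label{eq:L1}
\int_\lambda^{2\lambda}|\widehat\nu(\theta)|\,d\theta\lesssim\lambda^{(3-s-s')/2}.
\end{equation}
Multiplying \eqref{eq:sup} and \eqref{eq:L1} gives $\int_\lambda^{2\lambda}|\widehat\nu|^2\lesssim\lambda^{3-s-s'-\e_0}$. The exponent is negative, so $\nu\in L^2$.
\end{proof}

\section{The classification}\label{sec:proofs}

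If $\Phi$ has the form \eqref{eq:cyl}, then row and column operations give
\begin{equation}\label{eq:J}
J_\Phi=-(g')^3\,\psi_{uv}\,\det D(a,h)\,\det D(b,k).
\end{equation}
So where $J_\Phi\ne0$, the maps $g$, $(a,h)$ and $(b,k)$ are local diffeomorphisms, and $\psi_{uv}\neq0$.

\begin{lemma}\label{lem:normal}
Let $\Phi$ be analytic with $J_\Phi(x_0,y_0)\ne0$. Suppose that $\nabla_\xi^2p$, $\nabla_\xi m$ and $\nabla_xm$ vanish near $L(x_0,y_0,1)$, and that the same holds for $q$. Then $\Phi$ has the form \eqref{eq:cyl} near $(x_0,y_0)$.
\end{lemma}

\begin{proof}
Put $t_0=\Phi(x_0,y_0)$. Since $\partial_t\log p$ depends only on $t$, we have $p=c_1(t)\,p(t_0,x,\xi)$ with $c_1>0$ and $c_1(t_0)=1$. The function $p(t_0,x,\cdot)$ is affine and homogeneous, hence linear. The same applies to $q$. By \eqref{eq:pq}, there are nonvanishing analytic vector fields $\mathsf X$ in the $x$ variable and $\mathsf Y$ in the $y$ variable such that
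\[
c_1(\Phi)\,\mathsf X\Phi=1,\qquad c_2(\Phi)\,\mathsf Y\Phi=1,\qquad c_1(t_0)=c_2(t_0)=1.
\]
Let $C_1$ be a primitive of $c_1$, and put $\Psi=C_1(\Phi)$. Then $\mathsf X\Psi=1$ and $\mathsf Y\Psi=(c_1/c_2)(\Phi)$. The two fields commute, so $\mathsf X\mathsf Y\Psi=\mathsf Y\mathsf X\Psi=0$. As $\mathsf X\Phi\ne0$, the ratio $c_1/c_2$ is constant. Hence $\mathsf Y\Psi=1$.

Choose analytic coordinates $(a(x),h(x))$ and $(b(y),k(y))$ in which $\mathsf X=\partial_h$ and $\mathsf Y=\partial_k$. Then $\Psi-h-k$ depends only on $(a,b)$. This is \eqref{eq:cyl} with $g=C_1^{-1}$.
\end{proof}

\begin{remark}
Conversely, if $\Phi$ has the form \eqref{eq:cyl}, then $p$ is a function of $t$ times a linear function of $\xi$ with coefficients depending on $x$. For $\Phi=(1+x_2y_2)/(1+x_1y_1)$ one finds
\[
p=\frac{x_1\xi_1+tx_2\xi_2}{t(t-1)},
\]
and the same formula for $q$. This function has no cinematic curvature in either variable. It is not cylindrical, so Theorem \ref{thm:explicit} applies to it.
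\end{remark}

\begin{proof}[Proof of Theorem \ref{thm:main}(ii)]
Let $\sigma_0=\frac12\min\{\alpha-1,2-\alpha\}$. Choose $c\in(0,\sigma_0)$, depending only on $\alpha$, so small that $s=\alpha-c$ and $s'=3-\alpha-c$ satisfy
\[
2c<\e_0(\sigma_0),\qquad2c<\tfrac12\min\{\gamma(s),\gamma(s')\}.
\]
Then $s,s'$ satisfy the hypotheses of both Proposition \ref{prop:curved} and Proposition \ref{prop:cyl}. Let $\mu,\mu'$ be Frostman measures with these exponents and with $\supp\mu\times\supp\mu'\subset\Omega$. We show that $\nu$ is absolutely continuous. The theorem then follows by taking $\mu$ and $\mu'$ to be probability measures on $A$ and $B$.

Call a point with $J_\Phi\ne0$ \emph{good} if it is curved, or if $\Phi$ has the form \eqref{eq:cyl} near it with $\kappa_\psi\neq0$ there. Every good point has a product neighborhood on which the image of $\mu\times\mu'$ is absolutely continuous. For curved points this is Proposition \ref{prop:curved}. For the others it is Proposition \ref{prop:cyl} in the coordinates $(a,h)$ and $(b,k)$, since local diffeomorphisms preserve the Frostman condition and absolute continuity. Countably many such neighborhoods cover the good points. It remains to prove that $(\mu\times\mu')$-almost every point is good.

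The set $\{J_\Phi=0\}$ is null by Lemma \ref{lem:null}. So it suffices to show that each point with $J_\Phi\ne0$ has a neighborhood in which almost every point is good. On a small connected neighborhood $W$, consider the analytic functions obtained by evaluating
\[
\nabla^2_\xi p,\qquad\nabla_\xi m,\qquad\nabla_xm
\]
at $L(x,y,1)$, together with their analogues for $q$. By homogeneity, one of them vanishes on $W$ exactly when the original function vanishes on $L(W\times(0,\infty))$.

Suppose that one of the three functions attached to $p$ is not identically zero, and take the first such function in the order listed. Off its zero set, (C1), (C2) or (C3) holds, respectively. By Lemma \ref{lem:null}, almost every point of $W$ is curved. The same applies to $q$.

If all six functions vanish identically, Lemma \ref{lem:normal} gives the form \eqref{eq:cyl} on a smaller neighborhood, with $\psi_{uv}\neq0$. If $\kappa_\psi\equiv0$, then $\psi_{uv}$ is a product of a function of $u$ and a function of $v$. Integrating twice,
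\[
\psi(u,v)=\psi_1(u)\psi_2(v)+\psi_3(u)+\psi_4(v).
\]
Then $\Phi$ is of special form, contrary to assumption. Hence $\kappa_\psi\not\equiv0$, and almost every nearby point is good by Lemma \ref{lem:null}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(i)]
Inside the open set of Definition \ref{def:special}, choose a point $(x_0,y_0)$ with $J_\Phi\ne0$. By changing $h$, $k$ and $g$, we may assume that $a,h$ vanish at $x_0$ and $b,k$ vanish at $y_0$. By \eqref{eq:J}, local diffeomorphisms reduce the problem to the function $\Phi_0$ of \eqref{eq:model} on $[0,\ell]^2\times[0,\ell]^2$, for some small $\ell>0$.

We use Falconer's lattice construction \cite{Fal85}. Take a sufficiently rapidly increasing sequence $N_j$, $j\ge4$, and put
\[
q_j=\lfloor N_j^{\alpha-1}\rfloor,\qquad q'_j=\lfloor N_j^{2-\alpha}\rfloor,\qquad r_j=(jq_jq_j')^{-1}.
\]
For a sequence of positive integers $n=(n_j)$, let
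\[
E(n)=\{u\in[0,\ell]:\operatorname{dist}(u,n_j^{-1}\Z)\le r_j\text{ for all }j\ge4\}.
\]
For $n=q$, $q'$ and $qq'$, the standard bound for Cantor sets \cite[Example 4.6]{Fal14} gives
\[
\dim_HE(n)\ge\lim_j\frac{\log n_j}{\log(1/r_j)}.
\]
These limits are $\alpha-1$, $2-\alpha$ and $1$, respectively. Therefore the sets
\[
A=E(q)\times E(qq'),\qquad B=E(q')\times E(qq')
\]
have dimensions at least $\alpha$ and $3-\alpha$. For each $j$, the bounded set $\Delta_{\Phi_0}(A,B)$ lies within $O(r_j)$ of $(q_jq'_j)^{-1}\Z$. Its measure is thus $O(1/j)$ for every $j$, and so is zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:explicit}]
Take Frostman measures on $A$ and $B$ with $s=s'\in(19/13,3/2]$. Since $\Phi$ is not cylindrical, the proof of Theorem \ref{thm:main}(ii) shows that almost every point is curved. The hypothesis of Proposition \ref{prop:curved} reads $2s>3-(s-1)/6$, which is $s>19/13$.
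\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:dot}]
Let $u$ and $v$ be the arguments of $x$ and $y$. Where $x\cdot y\ne0$,
\[
\log|x\cdot y|=\log|x|+\log|y|+\psi(u,v),\qquad\psi=\log|\cos(u-v)|.
\]
Here $\psi_{uv}=\sec^2(u-v)$ and $\kappa_\psi=-2\sec^2(u-v)$. So all these points are good, and they have full measure by Lemma \ref{lem:null}. The proof of Theorem \ref{thm:main}(ii) applies with $\alpha=3/2$.
\end{proof}

Remark \ref{rem:main}(iii) follows in the same way, because $\psi=(u-v)^\ell$ has $\kappa_\psi=(\ell-2)(u-v)^{-2}$.

\section{Higher dimensions}\label{sec:higher}

We prove Theorem \ref{thm:higher} by showing that the operator of \cite{Pha26} has a folding canonical relation. For $d=1$ this was shown there. The functions $p$ and $q$ make the computation short in every dimension.

\begin{proof}[Proof of Theorem \ref{thm:higher}]
Let $\mathcal T$ be the operator from functions of $(x',y)$ to functions of $(x,y')$ with kernel
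\[
\delta_0\big(\Phi(x,y)-\Phi(x',y')\big),
\]
smoothly cut off near $x=x'=x_0$, $y=y'=y_0$. It is a Fourier integral operator of order $\frac12-d$. For real smooth $f,g$ supported close to $x_0,y_0$,
\begin{equation}\label{eq:pairing}
\|\Phi_*(f\otimes g)\|_2^2=\langle\mathcal T(f\otimes g),f\otimes g\rangle.
\end{equation}

The canonical relation is parametrized by the points $(x,y,x',y',\theta)$ with $\Phi(x,y)=\Phi(x',y')$. By symmetry, we may take $\theta>0$. Write
\[
(t,z)=L(x,y,\theta),\qquad(t,w)=L'(x',y',\theta).
\]
This identifies the relation with an open part of the hypersurface
\[
H(t,z,w):=p(t,z)-q(t,w)=0.
\]
Up to the sign of a covector, the left projection is $(t,z,w)\mapsto(z,w)$. It is a local diffeomorphism where $\partial_tH\ne0$, and a Whitney fold where $\partial_tH=0$ and $\partial_t^2H\ne0$.

We compute $\partial_t^2H$ at the base point. Fix $w=(y_0,\nabla_y\Phi(x_0,y_0))$. Define $x(t)$ and $\theta(t)$ by $L'(x(t),y_0,\theta(t))=(t,w)$, and define $z(t)=(x(t),\xi(t))$ by $L(x(t),y_0,\theta(t))=(t,z(t))$. Differentiating the first relation gives
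\[
\nabla_x\Phi\cdot\dot x=1,\qquad\dot\theta\,\nabla_y\Phi+\theta\,\dot x^T\nabla^2_{xy}\Phi=0.
\]
This system has a unique solution, since $J_\Phi\ne0$. On the other hand, differentiating \eqref{eq:pq} in $\theta$, $y$ and $x$ gives
\begin{gather*}
\nabla_\xi p\cdot\nabla_x\Phi=1,\qquad p_t\nabla_y\Phi+\theta(\nabla_\xi p)^T\nabla^2_{xy}\Phi=0,\\
p_t\nabla_x\Phi+\nabla_xp+\theta(\nabla^2_{xx}\Phi)\nabla_\xi p=0.
\end{gather*}
Hence $\dot x=\nabla_\xi p$, $\dot\theta=p_t$ and $\dot\xi=-\nabla_xp$. Since $q(t,w)=\theta(t)$, we obtain
\[
q_t(t,w)=p_t(t,z(t)),\qquad q_{tt}(t,w)=\big(p_{tt}+\{p,p_t\}\big)(t,z(t)).
\]
Thus $\partial_t^2H=-\{p,p_t\}\ne0$ at the base point. By continuity and homogeneity, $\partial_t^2H\ne0$ throughout if the cutoff is small enough. Exchanging $(x,y)$ with $(x',y')$ gives the same conclusion for the right projection.

By Theorem \ref{thm:classical}(iii), $\mathcal T$ maps $H^{-a}$ to $H^a$ with $a=\frac d2-\frac13$. The measure $\mu\times\mu'$ is $(s+s')$-Frostman on $\R^{2d}$. So it belongs to $H^{-a}$ when $s+s'>2d-2a=d+\frac23$. Apply \eqref{eq:pairing} to mollifications of $\mu$ and $\mu'$ and pass to a weak limit. This gives $\nu\in L^2$, and the theorem follows from Frostman's lemma.
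\end{proof}

For example, $\Phi(x,y)=x\cdot y+x_d^2$ has $J_\Phi=-(\Phi+x_d^2)$ and
\[
p=\frac{x\cdot\xi}{t+x_d^2},\qquad\{p,p_t\}=\frac{2x_d^2\,x\cdot\xi}{(t+x_d^2)^4}.
\]
Theorem \ref{thm:higher} applies at every point with $x_dJ_\Phi\ne0$.

\section{Final comments}\label{sec:final}

The constant $c$ in Theorem \ref{thm:main} is not explicit, because the exponent $\beta$ in Theorem \ref{thm:CD} is not. We do not expect $19/13$ to be optimal.

Functions with $J_\Phi\equiv0$ lie outside the scope of Theorem \ref{thm:EIT}, and we have not classified them. They include functions of $x$ and $y_1$ alone, for which the problem is close to that of exceptional sets for nonlinear projections.

For $d\ge3$, Theorem \ref{thm:higher} gives only a sufficient condition for an improvement. Sets of dimension $(d+1)/2$ can then lie in proper submanifolds, so a classification must also account for special forms that appear only after restricting $\Phi$ to a product of submanifolds. That problem remains open.

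\end{document}
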